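\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\OO{{\mathcal O}}
\def\DD{{\mathbf D}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\DB{\underline{\Omega}^0}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\PBs}{PBs}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Indecomposability of threefolds]{Semi-orthogonal indecomposability of threefolds not of general type}
\author{Claude}
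\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth projective threefolds, not of general type, whose bounded derived category has no non-trivial semi-orthogonal decomposition. They are exactly the minimal ones which are not fibered over a curve in surfaces with $p_g=q=0$. This proves, for all threefolds of Kodaira dimension at most two, the conjecture that a nef and effective canonical bundle forces indecomposability. It also shows that indecomposability is a deformation invariant in this range. For minimal threefolds of general type, we prove that any further decomposition requires a surface in the paracanonical base locus on which the canonical bundle is big.
\end{abstract}

\maketitle

\section{Introduction}

The bounded derived category $\DD^b(X)$ of a smooth projective variety is \emph{indecomposable} if it has no non-trivial semi-orthogonal decomposition (\emph{SOD}). The problem of recognizing such varieties has been guided by two conjectures, recorded in \cite{ko} and \cite{ca}.

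\begin{conjecture}\label{conj1}
If $\DD^b(X)$ is indecomposable, then $X$ is minimal, that is, $\omega_X$ is nef.
\end{conjecture}

\begin{conjecture}\label{conj2}
If $\omega_X$ is nef and effective, then $\DD^b(X)$ is indecomposable.
\end{conjecture}

The basic tool for the second one is due to Kawatani and Okawa \cite{ko}: one of the two components of any SOD is supported on the base locus of $\omega_X$. Lin \cite{li} replaced this locus by the \emph{paracanonical base locus}
\[
\PBs|\omega_X|=\bigcap_{\alpha\in\Pic^0X}\Bs|\omega_X\otimes P_\alpha|,
\]
and Caucci \cite{ca} identified the latter with the relative base locus of $\omega_X$ over the Albanese variety.

For surfaces the problem is solved. Okawa \cite{ok} treated the irregular ones, and Pirozhkov \cite{pi1} proved Conjecture \ref{conj2} by showing that on a minimal variety no non-zero component of an SOD is supported on a curve. Thus a surface has indecomposable derived category if and only if it is minimal and $(p_g,q)\neq(0,0)$.

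In dimension three, Conjecture \ref{conj1} holds by Wu and Zhang \cite{wz}, who also proved it for fourfolds. In the opposite direction, the results above apply when the base locus has dimension at most one. Beyond that, we know only of results for special classes, such as hyperelliptic varieties \cite{bdn} and the canonical stacks of certain threefolds on the Noether line \cite{cn}, and of the restrictions on supports found in \cite{pi2}. The difficulty is that the base locus may contain surfaces, and these may be reducible and singular.

Our main result is a complete answer for threefolds which are not of general type. By an \emph{acyclic fibration} of a threefold we mean a morphism onto a smooth curve whose general fiber is a connected surface with $p_g=q=0$.

\begin{theorem}\label{mainthm}
Let $X$ be a smooth projective threefold which is not of general type. The following are equivalent:
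\begin{enumerate}
\item[(i)] $\DD^b(X)$ is indecomposable;
\item[(ii)] $X$ is minimal and has no acyclic fibration;
\item[(iii)] $X$ is minimal, and $H^2(X,P_\alpha)\oplus H^3(X,P_\alpha)\neq0$ for some $\alpha\in\Pic^0X$.
\end{enumerate}
\end{theorem}

Taking $\alpha=0$ in (iii), we get

\begin{corollary}
Conjecture \ref{conj2} holds for all threefolds of Kodaira dimension at most two.
\end{corollary}

Theorem \ref{mainthm} follows from a statement about arbitrary minimal threefolds.

\begin{theorem}\label{surfthm}
Let $X$ be a minimal smooth projective threefold with no acyclic fibration, and assume that $\DD^b(X)$ has a non-trivial SOD. Then $X$ is of general type, and $\PBs|\omega_X|$ contains a surface $S$ such that $K_X^2\cdot S>0$ and $a_X(S)$ is a point.
\end{theorem}

It is asked in \cite{ca} whether Okawa's theorem on irregular surfaces extends to higher dimensions. Theorem \ref{mainthm} gives the precise form of this extension for threefolds not of general type. By Theorem \ref{surfthm} the same form holds in general type, provided that no such surface $S$ exists. Our method does not treat the threefolds containing such a surface, and we make no claim about them.

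Finally, indecomposability in families was studied in \cite{bbor} and \cite{ca}, under assumptions on the base locus of one fiber. In our range no such assumption is needed.

\begin{theorem}\label{family}
Let $\mathcal X\to T$ be a smooth projective family of threefolds not of general type, with $T$ a connected variety. If one fiber has indecomposable derived category, then all fibers do.
\end{theorem}

Here is the plan of the proof. A non-trivial SOD breaks the structure sheaf of some point into two pieces. In \S\ref{secsplit} we study these pieces on analytic neighborhoods of their support. The use of Serre duality and of topologically trivial twists comes from \cite{ko,li}, and the idea of twisting only near the support comes from \cite{pi1,pi2}. We add the observation that the pieces lift to certain finite covers. A tower of such covers, modeled on Papakyriakopoulos' proof of Dehn's lemma, reduces us to supports with vanishing first Betti number. In \S\ref{secfiber}, the Du Bois complex shows that such a support cannot lie in a fiber on which $\omega_X$ is torsion, unless the general fiber is an Enriques surface. The main step is \S\ref{secell}, which deals with supports lying over a curve in the base of an elliptic fibration. There we move the canonical divisor, in a neighborhood of the curve, off all components except those along which the fibration does not vary. The remaining components are then handled by covers.

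\vskip0.3truecm\noindent\textbf{Notations.}
We work over $\CC$ and use GAGA freely. Throughout, $X$ is a connected smooth projective threefold with Albanese morphism $a_X\colon X\to\Alb X$, and $P_\alpha$ is the line bundle given by $\alpha\in\Pic^0X$. A \emph{fibration} is a morphism with connected fibers onto a normal projective variety. A holomorphic line bundle is \emph{topologically trivial} if its integral first Chern class vanishes. A compact analytic subset has arbitrarily small open neighborhoods which deformation retract onto it. We pass to such neighborhoods whenever it is convenient.

\section{Prerequisites}

\subsection{Semi-orthogonal decompositions}
An SOD $\DD^b(X)=\langle\mathcal A,\mathcal B\rangle$ is a pair of strictly full triangulated subcategories with $\RHom(\mathcal B,\mathcal A)=0$, such that every object $e$ fits in an exact triangle $b\to e\to a$ with $a\in\mathcal A$ and $b\in\mathcal B$. It is non-trivial if $\mathcal A\neq0$ and $\mathcal B\ne0$.

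\subsection{Minimal threefolds}\label{minimal}
If $X$ is minimal, then $K_X$ is semiample \cite{ka} and $\chi(\OO_X)\le0$ \cite{mi}. For a fibration $f\colon X\to B$, the sheaves $R^if_*\omega_X$ are torsion-free \cite{kol}. The sheaves $R^i{a_X}_*\omega_X$ are GV-sheaves \cite{ha}. In particular, if one of them is non-zero, then some twist of it by $\Pic^0X$ has a non-zero section.

\subsection{The Du Bois complex}\label{dubois}
Let $W$ be a reduced projective scheme. Its Du Bois complex $\DB_W\in\DD^b(W)$ commutes with \'etale base change and satisfies $H^i(W,\DB_W)=\mathrm{Gr}^0_FH^i(W,\CC)$. This group vanishes for $i>\dim W$. The natural map $\OO_W\to\DB_W$ is surjective on hypercohomology \cite{db}, and its Grothendieck dual is injective on cohomology sheaves \cite[Theorem 3.3]{ks}.

\begin{lemma}\label{dblemma}
Assume that $W$ is connected, $\dim W\le2$ and $H^1(W,\QQ)=0$. If $L$ is a non-trivial torsion line bundle on $W$, then the map $H^2(W,L)\to H^2(W,\DB_W\otimes L)$ is non-zero.
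\end{lemma}

\begin{proof}
The cyclic \'etale cover defined by $L$ is connected. Taking eigenspaces on this cover, we see that the map in the statement is surjective and that $H^0(W,\DB_W\otimes L)=0$. Since $L$ is torsion,
\[
\chi(\DB_W\otimes L)=\chi(\DB_W)=1+h^2(W,\DB_W)>0.
\]
Hence $H^2(W,\DB_W\otimes L)\neq0$.
\end{proof}

\subsection{Elliptic fibrations}\label{ellprelim}
Let $f\colon X\to B$ be a fibration onto a surface, such that $K_X$ is $\QQ$-linearly equivalent to a pullback from $B$. The fiber over a general point of an irreducible curve $C\subset B$ is one of Kodaira's fibers. Let $m_C$ be its multiplicity. We call $C$ \emph{additive} if this fiber is not of type ${}_mI_n$ with $n\ge0$. Equivalently, the monodromy around $C$ fixes no non-zero class in $H^1(E,\QQ)$, where $E$ is a smooth fiber. We use the following standard facts.

\smallskip\noindent\textbf{(E1)} The pair $(B,\sum(1-1/m_C)C)$ is klt, by the canonical bundle formula \cite{fu,na}. So it is locally the quotient of a ball in $\CC^2$ by a finite linear group, branched to order $m_C$ along $C$. In particular $B$ is $\QQ$-factorial and has rational singularities.

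\smallskip\noindent\textbf{(E2)} The sheaf $f_*\omega_X$ is reflexive of rank one, because a power of $\omega_X$ is a pullback. Write
\[
f_*\omega_X=\OO_B(F),\qquad F=K_B+\lambda.
\]
Outside a finite set, $\OO_B(\lambda)$ is the Hodge bundle of the Jacobian fibration. The latter has a Weierstrass equation, minimal in codimension one, with coefficients $g_2\in H^0(B,4\lambda)$ and $g_3\in H^0(B,6\lambda)$. The additive curves are those along which both coefficients vanish. By Kodaira's formula, $\omega_X$ has order $m_C$ on the reduced fiber over a general point of $C$. If $m_C=1$, then $f_*\omega_X$ generates $\omega_X$ along that fiber. See \cite{fu,na} and \cite[Chapter V]{bhpv}.

\smallskip\noindent\textbf{(E3)} Let $V$ be a small contractible neighborhood of $y\in B$, such that $X_V=f^{-1}(V)$ retracts onto the fiber $X_y$. Let $V^\circ\subset V$ be the locus over which $f$ is smooth. A meridian of $C$ has order dividing $m_C$ in $H_1(X_V,\ZZ)/H_1(E,\ZZ)$, so this group is a quotient of the finite group in (E1). Together with the local invariant cycle theorem \cite[6.2.9]{bbd}, this gives
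\[
H^1(X_y,\QQ)\cong H^1(E,\QQ)^{\pi_1(V^\circ)}.
\]

\section{Splittings of points}\label{secsplit}

In this section $U$ is a complex manifold equipped with a local isomorphism $p\colon U\to X$. Compact analytic subsets of $U$ are finite over $X$, hence projective. Let $\DD_c(U)$ be the category of bounded complexes of $\OO_U$-modules whose cohomology is coherent with compact support. For $e\in\DD_c(U)$, Serre duality for $p_*e$ shows that $\mathrm R\Gamma(U,e)$ is dual to $\mathrm R\Gamma(U,e^\vee\otimes\omega_U)[3]$.

\begin{definition}
A \emph{splitting} on $U$ is an exact triangle
\begin{equation}\label{split}
b\longrightarrow\OO_x\longrightarrow a\xrightarrow{\ u\ }b[1]
\end{equation}
in $\DD_c(U)$, where $x\in U$ is a point, $a$ and $b$ are non-zero, and $\RHom(b,a)=0$. Its \emph{support} is $W=\Supp a\cup\Supp b$.
\end{definition}

A splitting restricts to a splitting on any open neighborhood of its support.

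\begin{lemma}\label{basic}
If $\DD^b(X)$ has a non-trivial SOD, then there is a splitting on $X$. For any splitting, $W=\Supp a=\Supp b$ is connected and contains $x$.
\end{lemma}

\begin{proof}
If there is no splitting on $X$, then every $\OO_x$ lies in $\mathcal A$ or in $\mathcal B$. In the first case no object of $\mathcal B$ has $x$ in its support, and in the second case no object of $\mathcal A$ does. So the two components of $\OO_X$ have disjoint supports, and one of these supports is $X$. It follows that all the $\OO_x$ lie in the same subcategory, and that the other one is zero.

Given a splitting, let $a'$ be a direct summand of $a$ with $x\notin\Supp a'$. Then $\RHom(b,a')=\RHom(\OO_x,a')=0$, so $\RHom(a,a')=0$ and $a'=0$. Hence $\Supp a$ is connected and contains $x$. The same argument applies to $b$, and $u$ is an isomorphism away from $x$.
\end{proof}

The next lemma is a local form of the arguments of \cite{ko,li}.

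\begin{lemma}\label{rigid}
Let \eqref{split} be a splitting, and let $L$ be a topologically trivial line bundle on $U$. Then $a\otimes L\cong a$, $b\otimes L\cong b$, and every section of $\omega_U\otimes L$ vanishes at all points of $W$.
\end{lemma}

\begin{proof}
Write $L=\exp(\eta)$ with $\eta\in H^1(U,\OO_U)$, and consider the holomorphic family $L_t=\exp(t\eta)$. By Grauert's theorem, $\RHom(b,a\otimes L_t)$ and $\RHom(b\otimes L_t,a)$ vanish for small $t$. The identity of $\OO_x$ then extends uniquely to morphisms, in both directions, between \eqref{split} and its twist by $L_t$. By uniqueness, these are mutually inverse. So $a$ and $b$ are invariant under $L_t$ for small $t$, and therefore for all $t$.

By duality we get $\RHom(a,b\otimes\omega_U\otimes L)=0$. Thus, for a section $s$ of $\omega_U\otimes L$, the composition $s\circ u$ is zero. On the open set $\{s\ne0\}$ this gives $u=0$ and $\OO_x\cong a\oplus b$. That is impossible near a point of $W$, where $a$ and $b$ are both non-zero.
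\end{proof}

A \emph{lattice cover} of $U$ is the principal $\Lambda/n\Lambda$-bundle determined by a homomorphism from $H_1(U,\ZZ)$ to a finitely generated free abelian group $\Lambda$, together with an integer $n\geq1$.

\begin{lemma}\label{cover}
Let $\pi\colon U'\to U$ be a lattice cover. Every splitting on $U$ is isomorphic to the pushforward of a splitting on $U'$.
\end{lemma}

\begin{proof}
The sheaf $\pi_*\OO_{U'}$ is a sum of flat line bundles attached to characters of $\Lambda$, and these are topologically trivial. By Lemma \ref{rigid}, $\pi_*\pi^*a$ and $\pi_*\pi^*b$ are sums of copies of $a$ and of $b$, respectively. In particular $\RHom(\pi^*b,\pi^*a)=0$. So the idempotents of $\pi^*\OO_x=\bigoplus\OO_{x'}$ extend uniquely to the pullback of \eqref{split}, which therefore decomposes into triangles $b_{x'}\to\OO_{x'}\to a_{x'}$. The deck group permutes these transitively, so each of them is a splitting. Finally, $\pi_*b_{x'}$ and $\pi_*a_{x'}$ are summands of sums of copies of $b$ and of $a$. The uniqueness argument of Lemma \ref{rigid} then identifies $\pi_*b_{x'}\to\OO_x\to\pi_*a_{x'}$ with \eqref{split}.
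\end{proof}

\begin{proposition}\label{tower}
Let $W$ be the support of a splitting on $X$. Then there is a splitting on some $p\colon U\to X$ whose support $W'$ satisfies $p(W')=W$ and $H^1(W',\QQ)=0$. In particular, $a_X(W)$ is a point.
\end{proposition}

\begin{proof}
Start with the given splitting on $U_0=X$. Suppose that we have a splitting $b_k\to\OO_{x_k}\to a_k$ on $p_k\colon U_k\to X$, whose support $W_k$ has $H^1(W_k,\QQ)\neq0$. Shrink $U_k$ so that it retracts onto $W_k$. A surjection $H_1(U_k,\ZZ)\to\ZZ$ defines a lattice cover $U_{k+1}\to U_k$ of degree two, with no section over $W_k$. Lift the splitting to $U_{k+1}$ by Lemma \ref{cover}.

We claim that this process stops. Let $\mathcal H_k$ be the sum of the cohomology sheaves of $a_k$, and let $Z_k\subset U_k$ be the subspace defined by its annihilator. Since ${p_k}_*\mathcal H_k\cong\mathcal H_0$, the sheaves ${p_k}_*\OO_{Z_k}$ form an increasing chain of coherent subalgebras of $\mathcal End(\mathcal H_0)$. If two consecutive terms were equal, then $Z_{k+1}\to Z_k$ would be an isomorphism, giving a section over $W_k$. So the chain is strictly increasing, hence finite.

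For the last assertion, note that $W'\to\Alb X$ lifts to the universal cover of $\Alb X$, and so it is constant.
\end{proof}

When $h$ is the identity, the following lemma recovers Pirozhkov's theorem on curves \cite{pi1}.

\begin{lemma}\label{curve}
Assume that $X$ is minimal. Let $h\colon U\to V$ be a holomorphic map to a normal complex space, such that $\omega_U\cong h^*L$ for a line bundle $L$ on $V$. Then the support of any splitting on $U$ satisfies $\dim h(W)\geq2$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma=h(W)$ has dimension at most one. Then $L$ has non-negative degree on each curve in $\Gamma$. By adding germs of hypersurfaces transversal to $\Gamma$ at general points, we find near $\Gamma$ an effective Cartier divisor $H$ which avoids $h(x)$ and has the same degrees as $L$. A class in $H^2(\Gamma,\ZZ)$ is determined by its degrees, so $\OO(H)\otimes L^{-1}$ is topologically trivial near $\Gamma$. The section defining $h^*H$ now contradicts Lemma \ref{rigid}.
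\end{proof}

\section{Fibers with torsion canonical bundle}\label{secfiber}

\begin{proposition}\label{fiber}
Let $f\colon X\to B$ be a fibration onto a curve or a surface, such that $K_X$ is $\QQ$-linearly equivalent to a pullback from $B$. If the general fiber is not an Enriques surface, then no splitting on $X$ is supported in a fiber of $f$.
\end{proposition}

\begin{proof}
Suppose that there is a splitting supported over $y\in B$. By Proposition \ref{tower}, we may replace it by a splitting on $p\colon U\to X$ whose support $W$ has $H^1(W,\QQ)=0$. The line bundle $\omega_U|_W$ is torsion. It is non-trivial, for otherwise Lemma \ref{rigid} would apply near $W$ with $L=\omega_U^{-1}$. By Lemma \ref{dblemma}, the map
\begin{equation}\label{nonzero}
H^2(W,\omega_U|_W)\longrightarrow H^2(W,\DB_W\otimes\omega_U)
\end{equation}
is non-zero. Let $W_2$ be the reduced divisor formed by the two-dimensional components of $W$. Then $H^2(W_2,\omega_U|_{W_2})\neq0$, so by adjunction and duality $\OO_{W_2}(W_2)$ has a non-zero section $s$. Let $S=\sum S_i$ be the sum of the components on which $s$ is not identically zero. Then $s$ comes from a section of $\OO_S(S)$ which is non-zero on every $S_i$. If $A$ is the pullback of an ample class on $X$, we deduce that $A\cdot S\cdot S_i\geq0$ for all $i$.

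Choose a non-zero holomorphic function $\varphi$ near $y$, whose zero set is connected and contains $y$. Write the divisor of $\varphi\circ f\circ p$ as $\sum e_iS_i+R$, where $e_i>0$ and $R$ is effective and contains no $S_i$. Then
\[
0=\sum e_i\,A\cdot S\cdot S_i+A\cdot S\cdot R.
\]
All terms are non-negative, so they all vanish. Hence $R\cap S=\varnothing$ and $\OO_S(S)\cong\OO_S$. Consequently $p(S)\subset X_y$ is open and closed in the connected set $f^{-1}(\{\varphi=0\})$. This is absurd if $B$ is a surface. So $B$ is a curve, and $S$ is a finite \'etale cover of the reduced fiber $G$ over $y$. Moreover $W=S$, because $W$ is connected and contained in $S\cup R$.

Now $W$ is Gorenstein, with $\omega_W\cong\omega_U|_W$. By \S\ref{dubois}, the Grothendieck dual of $\DB_W$ is $\mathcal M[2]$ for a subsheaf $\mathcal M\subset\omega_W$. The dual of \eqref{nonzero} is the map $H^0(W,\mathcal M\otimes\omega_W^{-1})\to H^0(W,\OO_W)=\CC$. As it is non-zero, $\mathcal M=\omega_W$, that is, $\OO_W\cong\DB_W$. It follows that $H^1(W,\OO_W)=0$. Also $H^2(W,\OO_W)=0$, since $\omega_W$ is a non-trivial torsion bundle. Thus $\chi(\OO_W)=1$, and the \'etale cover $W\to G$ must be an isomorphism.

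In particular $\OO_G(G)$ is trivial. By Zariski's lemma, $f^*y=mG$ for some $m$. An $m$-th root of a local coordinate at $y$ defines a connected \'etale cover of a neighborhood retracting onto $G$, so $\OO_G(G)$ has order exactly $m$. Hence $m=1$. The general fiber of $f$ therefore has $\chi(\OO)=1$ and torsion canonical bundle, and so it is an Enriques surface.
\end{proof}

\section{Elliptic threefolds}\label{secell}

In this section $X$ is minimal and $f\colon X\to B$ is as in \S\ref{ellprelim}. Set
\[
B^+=\{y\in B\ |\ H^1(X_y,\QQ)\neq0\}.
\]
By (E3), this set is disjoint from all additive curves.

\subsection{Local structure}

\begin{lemma}\label{local}
Let $y\in B$.
\begin{enumerate}
\item[(a)] If $y\notin B^+$, then $\omega_X$ is trivial near $X_y$. In particular $F$ is Cartier at $y$, and $f^*\OO_B(F)\cong\omega_X$ near $X_y$ via the natural map.
\item[(b)] We have $y\in B^+$ if and only if $\lambda$ is Cartier at $y$ and $g_2,g_3$ do not both vanish at $y$. In that case the $j$-invariant is a morphism to $\mathbb P^1$ near $y$, and $H^1(X_y,\QQ)$ has dimension $2$ if $j(y)\neq\infty$ and dimension $1$ if $j(y)=\infty$.
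\item[(c)] If $y\in B^+$, then $H_1(X_y,\ZZ)$ is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the notation of (E3).

(a) The sheaf $R^2f_*\omega_X$ is torsion-free of rank zero, hence zero. As the fibers have dimension at most two, the restriction of $\omega_X$ to the reduced fiber has no $H^2$. By Lemma \ref{dblemma} it is trivial. Now $\omega_X|_{X_V}$ comes from a character of $H_1(X_V,\ZZ)=H_1(X_y,\ZZ)$ of finite order, and this character must be trivial.

(b) Let $y\in B^+$. The local monodromy fixes a primitive cycle on $E$. Let $e$ be the frame of $\OO_B(\lambda)$ on $V^\circ$ with period $1$ on this cycle. The second period $\tau$ is defined modulo $\ZZ$. So $q=\exp(2\pi i\tau)$ is a bounded holomorphic function on $V^\circ$. It extends to $V$, and $|q|<1$ by the maximum principle. Up to non-zero constants,
\[
g_2=E_4(q)\,e^4,\qquad g_3=E_6(q)\,e^6,
\]
and the Eisenstein series $E_4,E_6$ have no common zero in the unit disc. Hence $e$ extends holomorphically in codimension one. It vanishes on no curve, because the Weierstrass equation is minimal. So $e$ generates $\OO_B(\lambda)$ on $V$, and $g_2,g_3$ have no common zero. The monodromy is trivial if $q(y)\ne0$, and is infinite and unipotent if $q(y)=0$. This gives the dimensions.

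Conversely, if $\lambda$ is Cartier at $y$ and $(g_2,g_3)(y)\neq(0,0)$, then the Jacobian fibration is near $y$ a deformation of a smooth or nodal cubic. Its monodromy fixes a non-zero class, so $y\in B^+$ by (E3).

(c) Let $H=H_1(X_V,\ZZ)$, let $H_0\subset H$ be the image of $H_1(E,\ZZ)$, and let $\gamma\in H$ be torsion. Lift the class of $\gamma$ in $H/H_0$ to an element of the linear group of (E1). Diagonalize it as $(\zeta^r,\zeta^{r'})$, with $\zeta=\exp(2\pi i/N)$ and $r,r'>0$. For general polynomials $v,v'$ of large degree, the arc
\[
t\longmapsto\bigl(t^rv(t^N),\,t^{r'}v'(t^N)\bigr)
\]
descends to a map from a small disc $\Delta$, with coordinate $t^N$, to $V$. This map sends $0$ to $y$ and the punctured disc into $V^\circ$, and the loop around $0$ represents $\gamma$ modulo $H_0$.

Let $S$ be a resolution of the component of $X\times_B\Delta$ which dominates $\Delta$. The image of $H_1(S,\ZZ)\to H$ contains $H_0$ and $\gamma$. The group $H_1(S,\ZZ)$ is the first homology group of a Kodaira fiber, so it is free of rank at most two. Its rank is at most one if $j(y)=\infty$. Thus, by (b), its rank does not exceed that of $H$. Since $H_0$ has finite index in $H$, the map $H_1(S,\ZZ)\to H$ is injective, and $\gamma=0$.
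\end{proof}

\begin{definition}
An irreducible curve $C\subset B$ is \emph{flat} if $C\subset B^+$ and $\lambda\cdot C=0$.
\end{definition}

For $C\subset B^+$ we have $12\lambda\cdot C=\deg(j|_C)$. So the second condition says that $j$ is constant on $C$.

\begin{lemma}\label{nonflat}
Let $C\subset B$ be an irreducible curve which is not flat.
\begin{enumerate}
\item[(a)] If $C$ is not additive, then $\lambda\cdot C\geq0$. If equality holds, then $K_B$ is not Cartier at some point of $C\setminus B^+$.
\item[(b)] We have $m_C=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) One of $g_2^3,g_3^2$ defines a divisor in $|12\lambda|$ which does not contain $C$. So $\lambda\cdot C\ge0$, and in case of equality this divisor is disjoint from $C$. In that case there is a point $y\in C\setminus B^+$, since $C$ is not flat. By Lemma \ref{local}, $F$ is Cartier at $y$ and $\lambda$ is not. Hence $K_B=F-\lambda$ is not Cartier at $y$.

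(b) Suppose that $m_C>1$. Then $\omega_X$ is non-trivial on the reduced fiber over a general point of $C$, so $C\subset B^+$ by Lemma \ref{local}(a). Thus $j$ is non-constant on $C$, and the general reduced fiber over $C$ is an elliptic curve. After a finite base change $C'\to C$ and a resolution, these curves form a non-isotrivial elliptic surface $S\to C'$ with a section, equipped with a morphism to $X$. A power of $\omega_X|_S$ is a pullback from $C'$. After a further base change, $\omega_X|_S$ is therefore a pullback from $C'$ twisted by a torsion line bundle. But $\pi_1(S)\cong\pi_1(C')$, because $S$ has singular fibers and no multiple fibers \cite[Chapter II]{fm}. So all torsion line bundles on $S$ come from $C'$, and $\omega_X|_S$ is trivial on the fibers. This is a contradiction.
\end{proof}

\subsection{Flat curves}

\begin{proposition}\label{flat}
Let $\Gamma\subset B$ be a connected union of flat curves. Then no splitting on $X$ is supported in $f^{-1}(\Gamma)$.
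\end{proposition}

\begin{proof}
The Weierstrass model restricts over $\Gamma$ to a bundle of isomorphic smooth cubics, or of nodal cubics. By (E3) and Lemma \ref{local}(b), the sheaf $\mathbb V=(R^1f_*\QQ)|_\Gamma$ is the local system of first cohomology groups of this bundle. So its monodromy group is cyclic, of order dividing $12$. Let $V$ be a neighborhood retracting onto $\Gamma$. Since $H_1(\Gamma,\ZZ)$ is free, $\mathbb V$ becomes trivial on a lattice cover $V'\to V$. Set $U'=X\times_BV'$, and let $\Gamma'\subset V'$ and $Z\subset U'$ be the preimages of $\Gamma$.

In the exact sequence
\[
H^1(Z,\QQ)\to H^0(\Gamma',\mathbb V)\to H^2(\Gamma',\QQ)\to H^2(Z,\QQ),
\]
the last map is injective, since each component of $\Gamma'$ is dominated by a curve in $Z$. So $H^1(Z,\QQ)\to H^1(Z_y,\QQ)$ is surjective for all $y\in\Gamma'$. Set $\Lambda=H_1(Z,\ZZ)/\mathrm{torsion}$. By Lemma \ref{local}(c), each group $H_1(Z_y,\ZZ)$ injects into $\Lambda$. Only finitely many subgroups of $\Lambda$ arise in this way, because $Z\to\Gamma'$ is a topological fiber bundle outside a finite set.

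Choose $m>0$ such that $\omega_X^{\otimes m}$ is the pullback of a line bundle on $B$. Then choose $n$ such that
\[
n\Lambda\cap H_1(Z_y,\ZZ)\subset mH_1(Z_y,\ZZ)\qquad\text{for all }y\in\Gamma'.
\]
After shrinking $V$, the pair $(\Lambda,n)$ defines a lattice cover $U''\to U'$. Near $Z_y$, the canonical bundle is given by a character of $H_1(Z_y,\ZZ)$ of order dividing $m$. It thus becomes trivial near the preimage of $Z_y$ in $U''$. So, if $h\colon U''\to V''$ is the Stein factorization of $U''\to V'$, then $\omega_{U''}$ is the pullback of a line bundle on $V''$.

A splitting supported in $f^{-1}(\Gamma)$ would lift to $U''$ by Lemma \ref{cover}. The image of its support in $V''$ would be finite over $\Gamma$, contradicting Lemma \ref{curve}.
\end{proof}

\subsection{Moving the canonical divisor}

\begin{proposition}\label{moving}
Let $\Gamma=\bigcup_{i\in I}\Gamma_i\subset B$ be a connected reduced curve. Assume one of the following:
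\begin{enumerate}
\item[(A)] $f_*\omega_X\otimes\beta$ has a non-zero section, for a numerically trivial line bundle $\beta$ on $B$;
\item[(B)] $\Gamma$ is the support of a fiber of a fibration $B\to Y$ onto a curve, and the general fiber $\Phi$ of $X\to Y$ has $q(\Phi)>0$.
\end{enumerate}
Then no splitting on $X$ is supported in $f^{-1}(\Gamma)$.
\end{proposition}

Since $B$ may be singular, we need an integral substitute for intersection numbers. For a Weil divisor $M$ on $B$, define
\[
d_i(M)=\deg\bigl(\nu_i^*\OO_B(M)/\mathrm{torsion}\bigr)\in\ZZ,
\]
where $\nu_i$ is the normalization of $\Gamma_i$.

Let $\Sigma\subset\Gamma$ be the finite set of points where $B$ or $\Gamma$ is singular. Take a general section of a sufficiently ample twist of $\OO_B(M)$, and divide it by a general section of the twisting bundle. The resulting rational section generates $\nu_i^*\OO_B(M)/\mathrm{torsion}$ over $\Sigma$. Its divisor $M^{\mathrm g}\sim M$ contains no $\Gamma_i$, is effective near $\Sigma$, and satisfies
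\begin{equation}\label{general}
d_i(M)=\sum_{y\in\Gamma_i\setminus\Sigma}(M^{\mathrm g}\cdot\Gamma_i)_y.
\end{equation}

\begin{lemma}\label{degrees}
\begin{enumerate}
\item[(a)] We have $d_i(M)=M\cdot\Gamma_i-\sum_{y\in\Gamma_i}o_{i,y}(M)$. Here $o_{i,y}(M)\geq0$ depends only on the local divisor class of $M$ at $y$, and vanishes exactly when $M$ is Cartier at $y$.
\item[(b)] We have $d_i(M+M')\geq d_i(M)+d_i(M')$. If $M$ is effective and does not contain $\Gamma_i$, then $d_i(M)\geq0$.
\item[(c)] Let $D$ be an effective divisor supported on $\Gamma$, and assume that $\OO_B(M)/\OO_B(M-D)$ has a non-zero section. Then there is a divisor $D'\neq D$ with $0\le D'\le D$, such that $d_i(M-D')\geq0$ for all $\Gamma_i\subset\Supp(D-D')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $o_{i,y}(M)$ be the smallest local intersection number of $\Gamma_i$ with the divisor of an element of $\OO_B(M)_y$. For $y\in\Sigma$ it equals $(M^{\mathrm g}\cdot\Gamma_i)_y$, so the formula follows from \eqref{general}.

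(b) The multiplication map $\OO_B(M)\otimes\OO_B(M')\to\OO_B(M+M')$ is an isomorphism at the generic point of $\Gamma_i$. For the second assertion, use the section defining $M$.

(c) Let the coefficient of $\Gamma_i$ in $D'$ be the order of vanishing of the section along $\Gamma_i$, or the coefficient of $\Gamma_i$ in $D$ if the section is zero at the generic point of $\Gamma_i$. By reflexivity, the section lies in $\OO_B(M-D')/\OO_B(M-D)$. In particular $D'\neq D$. For $\Gamma_i\subset\Supp(D-D')$, it induces a non-zero section of $\nu_i^*\OO_B(M-D')/\mathrm{torsion}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moving}]
Let $I_0\subset I$ index the flat components. By Proposition \ref{flat}, we may assume that $I_0\neq I$. For $J\subset I$, a \emph{$J$-solution} is an effective divisor $D$, possibly zero, supported on $\bigcup_{i\in J}\Gamma_i$ and such that
\[
d_i(F-D)\geq0\qquad\text{for all }i\in J.
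\]
Our aim is to find an $I$-solution supported on the flat components.

\smallskip\noindent\emph{Step 1: a minimal $I_0$-solution.}
In case (A), take the divisor of the given section. By Lemma \ref{degrees}(b), its part supported on $\Gamma$ is an $I$-solution. Fix a minimal $I$-solution $D$. By the same lemma, the flat part of $D$ is an $I_0$-solution, so there is a minimal $I_0$-solution $D_0\le D$.

In case (B), the flat components have negative definite intersection matrix, by Zariski's lemma. So they support an effective Cartier divisor which has negative degree on each of them. A large multiple of it is an $I_0$-solution. Again, let $D_0$ be a minimal $I_0$-solution.

In both cases we claim that
\begin{equation}\label{nosections}
H^0\bigl(\OO_B(K_B)/\OO_B(K_B-D_0)\bigr)=0.
\end{equation}
Otherwise, let $D'<D_0$ be given by Lemma \ref{degrees}(c). Along a flat curve $\lambda$ is Cartier of degree zero. So $d_i(F-D')=d_i(K_B-D')\geq0$ when $\Gamma_i\subset\Supp(D_0-D')$. For the other $i\in I_0$, we have $d_i(F-D')\geq d_i(F-D_0)+d_i(D_0-D')\geq0$. This contradicts the minimality of $D_0$.

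\smallskip\noindent\emph{Step 2: a criterion.}
Fix $s\in I\setminus I_0$. In this step and the next we prove that
\begin{equation}\label{goal}
d_s(F-D_0)\geq0.
\end{equation}
If $\Gamma_s$ is additive, then it is disjoint from $B^+$, and hence from $D_0$. In this case \eqref{goal} follows from Lemma \ref{local}(a) and the nefness of $K_X$. Assume now that $\Gamma_s$ is not additive, and set $N=D_0+\Gamma_s$. We show that \eqref{goal} follows from
\begin{equation}\label{chi}
\chi\bigl(\OO_B(N)/\OO_B\bigr)\le0.
\end{equation}

The sheaf $\OO_B(N)$ is Cohen--Macaulay, so
\[
\mathcal Ext^1\bigl(\OO_B(N)/\OO_B,\,\omega_B\bigr)\cong\OO_B(K_B)/\OO_B(K_B-N).
\]
By duality and \eqref{chi}, this sheaf has non-negative Euler characteristic. By \eqref{nosections}, the same is then true of its subsheaf $\OO_B(K_B-D_0)/\OO_B(K_B-N)$. The latter embeds, with finite cokernel, in the pushforward of $\nu_s^*\OO_B(K_B-D_0)/\mathrm{torsion}$. Riemann--Roch therefore gives $d_s(K_B-D_0)\geq-1$.

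At points of $B^+$ the divisor $\lambda$ is Cartier. The other points do not lie on $D_0$, and $F$ is Cartier there. So Lemma \ref{degrees}(a) gives
\[
d_s(F-D_0)-d_s(K_B-D_0)=\lambda\cdot\Gamma_s+\sum_{y\in\Gamma_s\setminus B^+}o_{s,y}(K_B).
\]
The right-hand side is positive by Lemma \ref{nonflat}(a), and the left-hand side is an integer. This proves \eqref{goal}, assuming \eqref{chi}.

\smallskip\noindent\emph{Step 3: proof of \eqref{goal}.}
By Step 2, we may assume that $\Gamma_s$ is not additive and that $\OO_B(N)/\OO_B$ has a non-zero section. Then parts (c) and (b) of Lemma \ref{degrees} give a divisor $P\neq0$ such that
\[
0\le P\le N,\qquad d_i(P)\geq0\quad\text{for all }i\in I.
\]

Consider case (A). If $\Gamma_s$ were a component of $D$, then $P\le D$, and $D-P$ would be an $I$-solution smaller than $D$. So $\Gamma_s$ is not a component of $D$, and $d_s(F-D_0)\geq d_s(F-D)\geq0$.

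Consider case (B), and let $C$ be a general fiber of $B\to Y$. We have $P\cdot\Gamma_i\geq d_i(P)\geq0$ for all $i$. By Zariski's lemma, $P$ is $c$ times the scheme-theoretic fiber supported on $\Gamma$, for some rational $c>0$. In particular $P\cdot\Gamma_i=0$, and then $P$ is Cartier by Lemma \ref{degrees}(a). By Riemann--Roch,
\[
\chi\bigl(\OO_B(P)/\OO_B\bigr)=-\tfrac12K_B\cdot P=c\,(1-g(C)).
\]
The divisor $N-P$ is supported on the flat components, which are negative definite. So $\OO_B(N-P)/\OO_B$ has no sections, by parts (c) and (a) of Lemma \ref{degrees}. Since $P$ is Cartier and numerically trivial on $\Gamma$, we get
\[
\chi\bigl(\OO_B(N)/\OO_B\bigr)=\chi\bigl(\OO_B(P)/\OO_B\bigr)+\chi\bigl(\OO_B(N-P)/\OO_B\bigr)\le c\,(1-g(C)).
\]
If $g(C)\geq1$, this is \eqref{chi}, and we are done.

Suppose that $g(C)=0$. Then $c$ is an integer. As $\Gamma_s$ has coefficient one in $P$, it has multiplicity one in the fiber. Since $q(\Phi)>0$ and $C$ is rational, the map $H^1(\Phi,\QQ)\to H^1(E,\QQ)$ is an isomorphism. Hence, near $\Gamma$, the local system given by the smooth fibers of $f$ is pulled back from a punctured disc in $Y$. A meridian of $\Gamma_s$ maps to a generator of the fundamental group of this punctured disc, and it fixes a non-zero class because $\Gamma_s$ is not additive. By (E3), $\Gamma\subset B^+$. Moreover, $j$ is constant on the general fibers $C$, where the monodromy is trivial, and so it is constant on $\Gamma$. Thus $\Gamma_s$ is flat, a contradiction.

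\smallskip\noindent\emph{Step 4: conclusion.}
We have shown that $D_0$ is an $I$-solution. On a small analytic neighborhood $V$ of $\Gamma$, write $(F-D_0)^{\mathrm g}=M_1+M_2$, where $M_1$ consists of the germs at the points of $\Sigma$. Then $M_1$ is effective. The divisor $M_2$ is Cartier, and by \eqref{general} it has non-negative degree on each $\Gamma_i$. As in Lemma \ref{curve}, after shrinking $V$ there is an effective Cartier divisor $H$, containing no $\Gamma_i$, such that $L=\OO_V(H-M_2)$ is topologically trivial. Then
\[
f_*\omega_X|_V\otimes L\cong\OO_V(D_0+M_1+H).
\]
The canonical section of this sheaf is a section of $\omega_X\otimes f^*L$ on $f^{-1}(V)$. By (E2) and Lemma \ref{nonflat}(b), it has no zeros on the fiber over a general point of any non-flat $\Gamma_i$.

Let $W\subset f^{-1}(\Gamma)$ be the support of a splitting. By Lemma \ref{rigid}, $f(W)$ contains no non-flat component of $\Gamma$. So $f(W)$ is a point or a connected union of flat curves. These cases are excluded by Propositions \ref{fiber} and \ref{flat}.
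\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{surfthm}}

\begin{lemma}\label{albanese}
Let $X$ be minimal.
\begin{enumerate}
\item[(a)] If $\PBs|\omega_X|=X$, then the Stein factorization $g\colon X\to Y$ of $a_X$ is a fibration onto a curve, and its general fiber $\Phi$ has $p_g(\Phi)=0$.
\item[(b)] $X$ has an acyclic fibration if and only if $H^2(X,P_\alpha)=H^3(X,P_\alpha)=0$ for all $\alpha\in\Pic^0X$. In this case $\DD^b(X)$ has a non-trivial SOD.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $p_g(X)=0$ and $\chi(\OO_X)\le0$, we have $q(X)>0$, so $\dim Y>0$. By the main theorem of \cite{ca}, the relative base locus of $\omega_X$ over $\Alb X$ is all of $X$. This means that $p_g(\Phi)=0$. Since $K_\Phi$ is nef, $\Phi$ is neither a point nor a curve.

(b) Let $g\colon X\to Y$ be an acyclic fibration. The sheaves $g_*\omega_X$ and $R^1g_*\omega_X$ are torsion-free of rank zero, and $R^2g_*\omega_X$ is a line bundle. By duality, $\mathrm Rg_*\OO_X=\OO_Y$. So $g^*\DD^b(Y)$ is a non-zero proper admissible subcategory of $\DD^b(X)$. Moreover $\Pic^0X=\Pic^0Y$ and $H^i(X,P_\alpha)=H^i(Y,P_\alpha)$, which gives the vanishing.

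Conversely, the vanishing of all the groups $H^3(X,P_\alpha)$ means that $\PBs|\omega_X|=X$. So (a) applies, and ${a_X}_*\omega_X=0$. Then
\[
H^0(\Alb X,R^1{a_X}_*\omega_X\otimes P_\alpha)=H^1(X,\omega_X\otimes P_\alpha)=H^2(X,P_\alpha^\vee)^\vee=0
\]
for all $\alpha$. By \S\ref{minimal}, $R^1{a_X}_*\omega_X=0$, that is, $q(\Phi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfthm}]
By Lemma \ref{basic} there is a splitting on $X$, and its support $W$ is connected. By Lemma \ref{rigid} and Proposition \ref{tower}, $W\subset\PBs|\omega_X|$ and $a_X(W)$ is a point.

Assume first that $\PBs|\omega_X|=X$, and let $g\colon X\to Y$ and $\Phi$ be as in Lemma \ref{albanese}(a). Then $W$ lies in a fiber of $g$. By hypothesis $q(\Phi)>0$, so $\chi(\OO_\Phi)\le0$ and $\kappa(\Phi)\in\{0,1\}$. For $A$ ample on $Y$, the semiample divisor $K_X+g^*A$ defines a fibration $f\colon X\to B$ over $Y$. Here $\dim B=1+\kappa(\Phi)$, and $K_X$ is $\QQ$-linearly equivalent to a pullback from $B$. We contradict Proposition \ref{fiber} if $\kappa(\Phi)=0$, and case (B) of Proposition \ref{moving} if $\kappa(\Phi)=1$.

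So there is a divisor $G\in|\omega_X\otimes P_\alpha|$ for some $\alpha$, and $W\subset G$. Let $f\colon X\to B$ be the fibration defined by the semiample divisor $K_X$. Since $G$ is numerically trivial on the fibers of $f$, it is disjoint from the general one.

If $\kappa(X)=0$, then $G$ is empty, which is absurd.

If $\kappa(X)=1$, then $W$ lies in a fiber of $f$. The canonical bundle of the general fiber is the restriction of $P_\alpha^\vee$, so this fiber is not an Enriques surface. This contradicts Proposition \ref{fiber}.

If $\kappa(X)=2$, then $\Gamma=f(W)$ is a curve, by Proposition \ref{fiber}. Suppose that $a_X$ does not contract the general fiber $E$ of $f$. Then $H^1(X,\QQ)\to H^1(E,\QQ)$ is surjective, so $B^+=B$ and $j$ is constant. All curves in $B$ are flat, and we contradict Proposition \ref{flat}. Suppose instead that $a_X$ contracts $E$. Then $a_X$ factors through $B$, because $B$ has rational singularities. So $P_\alpha=f^*\beta$ with $\beta$ numerically trivial, and we contradict case (A) of Proposition \ref{moving}.

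Hence $X$ is of general type. By the base point free theorem, $\omega_X$ is the pullback of an ample line bundle on $B$. Lemma \ref{curve} gives $\dim f(W)\geq2$. As $W\subset G$, some component of $W$ is a surface $S$ with $K_X^2\cdot S>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $X$ is not minimal, then $\DD^b(X)$ has a non-trivial SOD by \cite[Theorem 1.2]{wz}. Together with Lemma \ref{albanese}(b), this shows that (i) implies (ii). The same lemma shows that (ii) and (iii) are equivalent. Finally, (ii) implies (i) by Theorem \ref{surfthm}.
\end{proof}

\section{Indecomposability in families: proof of Theorem \ref{family}}

It is enough to show that condition (iii) of Theorem \ref{mainthm} holds for all fibers or for none. Nefness of the canonical bundle is constant in a connected smooth projective family \cite{wi}. Over a contractible open subset of $T$, identify the fundamental groups of the fibers $\mathcal X_t$. The line bundles $P_\alpha$ on each fiber correspond to the characters $\rho$ in the identity component of the group of unitary characters. For fixed $\rho$, the Hodge decomposition gives
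\[
\dim H^k(\mathcal X_t,\CC_\rho)=\sum_{p+q=k}h^q(\mathcal X_t,\Omega^p_{\mathcal X_t}\otimes_\CC\CC_\rho).
\]
The left-hand side is independent of $t$, and each term on the right is upper semicontinuous. So each term is constant, and the case $p=0$ gives the claim.\qed

\end{document}
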